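\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\bf Instability of all real normalized solutions for focusing $L^2$-supercritical Schr\"odinger equations and systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the standing waves generated by the solutions of
$$-\Delta u_j+\la_ju_j=\partial_jF(u)\quad\text{in }\R^N,\qquad \int_{\R^N}|u_j|^2=a_j^2,\qquad j=1,\dots,m.$$
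When $F$ is a sum of $L^2$-supercritical, Sobolev subcritical homogeneous terms which are nonnegative and convex in the densities $|u_j|^2$, we prove that every real solution is linearly and orbitally unstable. Critical terms may be added. Nothing is assumed about the symmetry, sign, energy, Morse index, nondegeneracy or multipliers of the solution. For the pure power equation this extends Grillakis' theorem from radial bound states to all real ones. For positive solutions convexity is not needed, and we also treat couplings $|u_1|^{r_1}|u_2|^{r_2}$ with any $r_1,r_2>1$. In particular, all positive solutions of the cubic system in $\R^3$ are unstable, which answers a question of Bartsch, Jeanjean and Soave.

\medskip\noindent{\bf Key words:} Schr\"odinger system; Normalized solutions; Excited states; Orbital instability.

\noindent{\bf Mathematics Subject Classification:} 35Q55, 35B35, 35J50.
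\end{abstract}

\section{Introduction}

Let $N\ge2$ and $m\ge1$, and consider the Schr\"odinger system
\begin{equation}\label{nls}
-i\partial_t\Phi=\Delta\Phi+\nabla F(\Phi),\qquad \Phi=\Phi(x,t)\in\C^m,\quad (x,t)\in\R^N\times\R .
\end{equation}
Here $F(z)$ depends only on $|z_1|,\dots,|z_m|$, and the gradient is taken in $\C^m=\R^{2m}$. The main examples come from nonlinear optics and from mixtures of Bose--Einstein condensates:
\begin{align}
F(z)&=\tfrac1p|z|^p, && m=1,\label{power}\\
F(z)&=\tfrac{\mu_1}p|z_1|^p+\tfrac{\mu_2}q|z_2|^q+\beta|z_1|^{r_1}|z_2|^{r_2}, && \mu_1,\mu_2,\beta>0,\quad r_1,r_2>1,\label{two}\\
F(z)&=\tfrac14\textstyle\sum_{j,l}\beta_{jl}|z_j|^2|z_l|^2, && N=3,\quad \beta_{jl}=\beta_{lj}\in\R.\label{cubic}
\end{align}
The flow formally preserves each mass $\int|\Phi_j|^2$ and the energy
$$I(\Phi)=\int_{\R^N}\tfrac12|\nabla\Phi|^2-F(\Phi).$$
A standing wave $\Phi_j=e^{i\la_jt}u_j(x)$ with masses $a_j^2$ corresponds to a \emph{normalized solution}, that is, to a function $u\in H^1\setminus\{0\}$ and multipliers $\la_j\in\R$ with
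\begin{equation}\label{ell}
-\Delta u+\la u=\nabla F(u),\qquad \int_{\R^N}|u_j|^2=a_j^2,\qquad \la=\diag(\la_1,\dots,\la_m).
\end{equation}
One reason for prescribing the masses is to find out which standing waves persist under perturbation. This is the question studied here.

The nonlinearity given by \eqref{two} is not locally Lipschitz when $r_j<2$, so we use a definition which does not presuppose uniqueness for the Cauchy problem. A distributional solution of \eqref{nls} is called \emph{admissible} if it is weakly continuous in $H^1$, preserves the masses and satisfies $I(\Phi(t))\le I(\Phi(0))$. The orbit of $u$ is
$$\mc O=\big\{\big(e^{i\theta_1}u_1(\cdot+y),\dots,e^{i\theta_m}u_m(\cdot+y)\big):\theta\in\R^m,\ y\in\R^N\big\}.$$

\begin{definition}
A solution $u$ of \eqref{ell} is \emph{linearly unstable} if the linearized operator \eqref{A} has an eigenvalue $s>0$. It is \emph{orbitally unstable} if there are $\e_0>0$ and initial data tending to $u$ in $H^1$ for which no admissible solution exists on $[0,\infty)$ and satisfies $\sup_{t\ge0}\dist_{H^1}(\Phi(t),\mc O)\le\e_0$.
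\end{definition}

When the Cauchy problem is well posed, this is the usual notion of orbital instability. The relevant exponents are $\bar p=2+\frac4N$ and $2^*=\frac{2N}{N-2}$. For $N=2$ we set $2^*=\infty$, and all exponents are finite.

For the power \eqref{power}, the ground state is stable if $p<\bar p$ (T.~Cazenave and P.-L.~Lions \cite{CL}) and unstable if $\bar p<p<2^*$ (H.~Berestycki and T.~Cazenave \cite{BC}). The latter proof uses minimality, and it leaves the question whether the other bound states are unstable too; see \cite[Section 8.2]{Caz}. For $p>\bar p$, M.~Grillakis \cite{Gr} proved linear instability of the real \emph{radial} solutions (see also C.~Jones \cite{Jo}), and T.~Mizumachi \cite{Miz} treated planar vortices. V.~Georgiev and M.~Ohta \cite{GO} showed that linear instability implies orbital instability for Sobolev subcritical scalar equations. These results leave out the many nonradial real solutions \cite{BW,MPW,JL}, some of which have no symmetry at all \cite{AMPW}.

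For systems the question already arises for positive solutions. H.~Li and W.~Zou \cite{LZ} found positive normalized ground states for \eqref{two} when $N=3,4$. They treated mixed exponents, and also the case $\bar p<p,q,r_1+r_2<2^*$, where every $\beta>0$ is allowed if $r_1,r_2<2$. But positive solutions need not minimize the energy on the Pohozaev manifold. For \eqref{cubic}, T.~Bartsch, L.~Jeanjean and N.~Soave \cite{BJS} constructed positive solutions for large and for small couplings. They proved that the former are unstable, and stated after \cite[Theorem 1.8]{BJS} that the stability of the latter is open. For two components these have constrained Morse index two, so the parity criterion of \cite{GSS} does not apply either. Further positive solutions were found in \cite{BS,BZZ}.

To state our results, write $\ga_p=\frac{N(p-2)}{2p}$. Thus $p\ga_p>2$ iff $p>\bar p$, and $\ga_p<1$ iff $p<2^*$. We use the following assumption.
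\begin{itemize}
\item[(F)] $F=F_1+\dots+F_n$, where $F_k\in C^2(\C^m,\R)$ is homogeneous of degree $p_k\in(2,2^*]$, and $F_k(z)=G_k(|z_1|^2,\dots,|z_m|^2)$ with $G_k\in C^1([0,\infty)^m)$. If $n\ge2$, then every $F_k\ge0$.
\end{itemize}
We call $F$ \emph{focusing} if every $G_k$ is convex.

\begin{theorem}\label{T1}
Assume {\rm(F)} with $p_k\ge\bar p$ for all $k$. Let $u$ be a real solution of \eqref{ell}, with arbitrary $\la_j\in\R$, such that $F_k(u)\not\equiv0$ for some $k$ with $\bar p<p_k<2^*$. Then $u$ is linearly and orbitally unstable in each of the following cases:
\begin{itemize}
\item[(1)] $F$ is focusing;
\item[(2)] all components of $u$ are positive.
\end{itemize}
\end{theorem}

The condition on $F_k(u)$ is automatic if all $p_k$ lie in $(\bar p,2^*)$. We record two special cases.

\begin{corollary}\label{C1}
Let $\bar p<p<2^*$. Every nonzero real $H^1$ solution of $-\Delta u+\la u=|u|^{p-2}u$ is linearly and orbitally unstable. For $N\ge3$ and $\mu>0$, the same holds for
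\begin{equation}\label{soave}
-\Delta u+\la u=\mu|u|^{p-2}u+|u|^{2^*-2}u .
\end{equation}
\end{corollary}

\begin{corollary}\label{C2}
For the cubic system \eqref{cubic}, with any number of components and any matrix $(\beta_{jl})$, every positive normalized solution is linearly and orbitally unstable. If $(\beta_{jl})$ is positive semidefinite, then so is every real normalized solution.
\end{corollary}

\begin{remark}
Corollary \ref{C2} settles the question in \cite{BJS}. Equation \eqref{soave} was studied by N.~Soave \cite{So}, whose instability results concern ground states. Our proof also bounds the growth rate: for \eqref{power} it gives
$$s\ge2\Big(N-\frac4{p-2}\Big)\frac{\la|u|_2^2}{|x\cdot\nabla u+\frac N2u|_2^2}.$$
\end{remark}

Assumption (F) excludes \eqref{two} when $\min\{r_1,r_2\}<2$, which is always so if $N\ge4$ and $r:=r_1+r_2<2^*$. Our second theorem covers this case, and mixed exponents as well. Let $\tau\star u=e^{N\tau/2}u(e^\tau\cdot)$ and $\psi_u(\tau)=I(\tau\star u)$. Every solution lies on the Pohozaev manifold $\{\psi_u'(0)=0\}$. As in \cite{So,LZ}, we denote by $\mc P^-$ the part where $\psi_u''(0)<0$.

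\begin{theorem}\label{T2}
Let $N\ge3$, and let $F$ be given by \eqref{two} with $2<p,q,r\le2^*$. Every positive solution $u\in\mc P^-$ of \eqref{ell} with $\la_1,\la_2>0$ is linearly and orbitally unstable. In particular, if $N=3,4$ and $\bar p<p,q,r\le2^*$, then every positive normalized solution is linearly and orbitally unstable.
\end{theorem}

\begin{remark}
The proof applies to any positive solution with $\la_1,\la_2>0$ whose Morse index on the mass constraint is at least one. Theorem \ref{T1}\,(1) extends to vortices; see Remark \ref{vortex}. We do not settle the case of general complex profiles, or of sign-changing solutions when $F$ is not focusing. We do not claim that the instability is by blow-up.
\end{remark}

The criteria of \cite{Gr,Jo} compare the Morse indices of two linearized operators. For the pure power and a nondegenerate solution, that comparison also yields the linear part of Corollary \ref{C1}. We follow instead the top eigenvalue of an operator of Birman--Schwinger type. This requires neither knowledge of the kernels nor a spectral gap, and it lets us test each term $F_k$ with its own scaling. We then pass to orbital instability by a compactness argument without Strichartz estimates, which is why critical and non-Lipschitz terms are allowed.

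Section 2 contains the instability criteria. Theorems \ref{T1} and \ref{T2} are proved in Sections 3 and 4. Appendix A contains the compactness argument, and Appendix B a decay estimate. We write $|\cdot|_2$ and $\|\cdot\|$ for the norms of $L^2$ and $H^1$, and $\ip\cdot\cdot$ for the real $L^2$ product and the associated duality. The standard basis of $\R^m$ is $e_1,\dots,e_m$. Positive constants $c,C$ may depend on the solution $u$.

\section{Preliminaries}

In this section, either $F$ satisfies (F) and $u$ is a real solution of \eqref{ell}, or $F$ is given by \eqref{two} and $u$ is a positive solution. In the second case $F_1,F_2,F_3$ are the three terms of \eqref{two}, and they are smooth near every value of $u$. By the Brezis--Kato argument (cf.\ \cite[Appendix B]{LZ}) and elliptic estimates, $u\in H^2\cap C^2$ and $u(x)\to0$ as $|x|\to\infty$. With $f_k=\int F_k(u)$, the Pohozaev identity is
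\begin{equation}\label{poh}
|\nabla u|_2^2=\sum_kp_k\ga_{p_k}f_k .
\end{equation}

Let $S(\Psi)=I(\Psi)+\frac12\sum_j\la_j|\Psi_j|_2^2$. In the variables $\Psi_j=e^{-i\la_jt}\Phi_j$, system \eqref{nls} becomes $\partial_t\Psi=-iS'(\Psi)$. Its linearization at $u$ is the real-linear operator
\begin{equation}\label{A}
\mc A=-i\mc L,\qquad \mc L=-\Delta+\la-D^2F(u).
\end{equation}
Put $V_{kj}=2\partial_jG_k(u_1^2,\dots,u_m^2)$ and $V_j=\sum_kV_{kj}$. Let
$$W_k=D^2(F_k|_{\R^m})(u)-\diag(V_{k1},\dots,V_{km}),\qquad W=\sum_kW_k.$$
For real $a,b$ we have $\mc L(a+ib)=L_+a+iL_-b$, where
$$L_-=\diag(-\Delta+\la_j-V_j),\qquad L_+=L_--W .$$
Hence $\mc A(a+ib)=s(a+ib)$ means
\begin{equation}\label{eig}
L_-b=sa,\qquad L_+a=-sb .
\end{equation}
The equation for $u$ and Euler's identity give
\begin{equation}\label{euler}
L_-(u_je_j)=0,\qquad W_ku=(p_k-2)\nabla F_k(u),\qquad u\cdot\nabla F_k(u)=p_kF_k(u).
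\end{equation}
We assume from now on that $V_j$ and $W$ are bounded, so that $L_\pm$ are self-adjoint with domain $H^2$. Under (F) these potentials even vanish at infinity. For \eqref{two}, see Lemma \ref{pot}.

\begin{lemma}\label{scal}
Suppose $|x|\nabla u\in L^2$. Then $Z=x\cdot\nabla u$ and $Y=Z+\frac N2u$ belong to $H^2$, $\int Y_ju_j=0$ for all $j$, and
\begin{gather}
L_+Z=2\nabla F(u)-2\la u,\qquad \ip{L_+Z}Z=(2-N)|\nabla u|_2^2,\label{Z}\\
\ip{L_+Y}Y=\psi_u''(0)=-\sum_kp_k\ga_{p_k}(p_k\ga_{p_k}-2)f_k.\label{Y}
\end{gather}
\end{lemma}
\begin{proof}
Applying $x\cdot\nabla$ to \eqref{ell} gives $L_+Z=-2\Delta u$ in distributions, so $Z\in H^2$. Integration by parts gives $\int Y_ju_j=0$ and the rest of \eqref{Z}. By \eqref{euler},
$$\ip{L_+Y}Y=(2-N)|\nabla u|_2^2+2N|\nabla u|_2^2-\frac{N^2}4\sum_kp_k(p_k-2)f_k .$$
By \eqref{poh} this equals $2|\nabla u|_2^2-\sum_k(p_k\ga_{p_k})^2f_k=\psi_u''(0)$, and \eqref{Y} follows.
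\end{proof}

For $s>0$ let $R_s=L_-(L_-^2+s^2)^{-1}$. This self-adjoint operator maps $L^2$ into $H^2$. It is norm continuous in $s$ and has norm at most $\frac1{2s}$ on $L^2$. A direct computation shows that
\begin{equation}\label{BS}
\text{if } a=R_sWa,\text{ then $a$ and } b=s(L_-^2+s^2)^{-1}Wa\text{ solve \eqref{eig}.}
\end{equation}
In our first criterion $L_-$ may have negative spectrum, a large kernel, and essential spectrum at $0$.

\begin{lemma}\label{crit1}
Suppose $W=B^TB$, where $B$ is a bounded matrix function, possibly rectangular, which vanishes at infinity. Suppose that $w\in H^2$ and $\eta\in L^2$ satisfy
$$B^T\eta-L_-w\in\ker L_-,\qquad D:=\ip{L_-w}w-|\eta|_2^2>0 .$$
Then $\mc A$ has an eigenvalue $s\ge 2D/|w|_2^2$.
\end{lemma}
\begin{proof}
We have $\eta\ne0$, since otherwise $L_-w=0$ and $D=0$. The operator $T_s=BR_sB^T$ is compact and self-adjoint. The top $\Lambda(s)$ of its spectrum is continuous in $s$ and tends to $0$ as $s\to\infty$. Now $R_s$ vanishes on $\ker L_-$, and
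$$\frac{t^3}{t^2+s^2}=t-\frac{ts^2}{t^2+s^2}\ge t-\frac s2\qquad\text{for all }t\in\R .$$
Therefore, by the spectral theorem,
$$\ip{T_s\eta}\eta=\ip{R_sL_-w}{L_-w}\ge\ip{L_-w}w-\frac s2|w|_2^2=|\eta|_2^2+D-\frac s2|w|_2^2 .$$
So $\Lambda(s_0)\ge1$ for $s_0=2D/|w|_2^2$, and $\Lambda(s)=1$ for some $s\ge s_0$. Take $\xi\ne0$ with $T_s\xi=\xi$, and let $a=R_sB^T\xi$. Then $Ba=\xi$, so $a\neq0$ and $a=R_sWa$. We conclude by \eqref{BS}.
\end{proof}

The second criterion is a version of the classical one for $L_-\ge0$; cf.\ \cite{VK,Gr}.

\begin{lemma}\label{crit2}
Suppose that all $u_j>0$, and that $W=W^0-W^1$ with bounded symmetric matrices such that $W^0\to0$ at infinity and $W^1\ge0$. If some $w\in H^1$ satisfies $\ip{L_+w}w<0$ and $\int w_ju_j=0$ for all $j$, then $u$ is linearly unstable.
\end{lemma}
\begin{proof}
A positive eigenfunction of a Schr\"odinger operator is its simple ground state. Hence $L_-\ge0$ and $w\perp\ker L_-$. Replacing $w$ by $\mathbf 1_{[\e,1/\e]}(L_-)w$ with $\e$ small, we may define $\eta=R_s^{-1/2}w$. Let $T_s=R_s^{1/2}WR_s^{1/2}$. For small $s$,
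$$|\eta|_2^2=\ip{L_-w}w+s^2\ip{L_-^{-1}w}w<\ip{Ww}w=\ip{T_s\eta}\eta .$$
As before, the top of the spectrum of $T_s$ equals $1$ for some $s>0$. Since $T_s$ is a compact operator minus a nonnegative one, its essential spectrum lies in $(-\infty,0]$. So $T_s\xi=\xi$ for some $\xi\ne0$, and \eqref{BS} applies to $a=R_s^{1/2}\xi\ne0$.
\end{proof}

The last lemma is proved in Appendix A.

\begin{lemma}\label{nonlin}
A linearly unstable solution $u$ is orbitally unstable in each of the following cases:
\begin{itemize}
\item[(1)] $F$ satisfies {\rm(F)};
\item[(2)] there are $c,C>0$ and a ball $\Omega$ such that $\ip{\mc Lw}w\ge c\|w\|^2-C\int_\Omega|w|^2$ on $H^1$ and, as $\|w\|\to0$,
\begin{gather}
c\|w\|^2-C\int_\Omega|w|^2\le S(u+w)-S(u)\le C\|w\|^2,\label{gard}\\
\ip{S'(u+w)-\mc Lw}\varphi=o(\|w\|)\quad\text{for each }\varphi\in C_c^\infty(\R^N,\C^m).\label{cons}
\end{gather}
\end{itemize}
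\end{lemma}

\section{The purely $L^2$-supercritical case}

Throughout this section $F$ satisfies (F). For a solution $u$ we define
$$D(u)=\sum_k\frac{2p_k}{p_k-2}\,(p_k\ga_{p_k}-2)(1-\ga_{p_k})\,f_k .$$
The coefficient of $f_k$ is positive for $\bar p<p_k<2^*$ and vanishes at both ends.

\begin{lemma}\label{key}
Let $F$ be focusing, and let $u$ be a real solution with $|x|\nabla u\in L^2$ and $D(u)>0$. Then $\mc A$ has an eigenvalue $s\ge2D(u)/|Y|_2^2$.
\end{lemma}
\begin{proof}
For $a\in\R^m$, the convexity of $G_k$ gives
$$F_k(u+ta)\ge F_k(u)+\frac12\sum_jV_{kj}(2tu_ja_j+t^2a_j^2).$$
Comparing the terms of order $t^2$, we get $W_k\ge0$. Define
$$Ba=\big(W_k^{1/2}a\big)_{k=1}^n,\qquad \eta=\Big(W_k^{1/2}\Big(Z+\frac2{p_k-2}u\Big)\Big)_{k=1}^n .$$
Then $B^TB=W$, and $B$ vanishes at infinity. By \eqref{euler} and \eqref{Z},
$$B^T\eta=WZ+2\nabla F(u)=L_-Z+2\la u=L_-Y+2\la u,$$
and $\la u=\sum_j\la_ju_je_j\in\ker L_-$. Since $\int\nabla F(u)\cdot Z=-N\sum_kf_k$, we also have
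$$|\eta|_2^2=\ip{WZ}Z-4N\sum_kf_k+\sum_k\frac{4p_k}{p_k-2}f_k .$$
Now $\ip{L_-Y}Y=\ip{L_-Z}Z=\ip{L_+Z}Z+\ip{WZ}Z$. Hence \eqref{Z} and \eqref{poh} yield
$$\ip{L_-Y}Y-|\eta|_2^2=\sum_k\Big((2-N)p_k\ga_{p_k}+4N-\frac{4p_k}{p_k-2}\Big)f_k .$$
With $d=p_k-2$, the bracket factors as
$$\frac{(Nd-4)\big(4-(N-2)d\big)}{2d}=\frac{2p_k}{p_k-2}(p_k\ga_{p_k}-2)(1-\ga_{p_k}).$$
Thus $\ip{L_-Y}Y-|\eta|_2^2=D(u)$, and Lemma \ref{crit1} applies with $w=Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{decay}, $|x|\nabla u\in L^2$. All $f_k$ are nonnegative, and $f_k>0$ for some $k$ with $\bar p<p_k<2^*$. For $n\ge2$ this follows from $F_k\ge0$, and for $n=1$ from \eqref{poh}. Hence $D(u)>0$, and $\ip{L_+Y}Y<0$ by \eqref{Y}.

In case (1), $u$ is linearly unstable by Lemma \ref{key}. In case (2), it is linearly unstable by Lemma \ref{crit2} with $w=Y$ and $W^1=0$. In both cases Lemma \ref{nonlin}\,(1) gives orbital instability.
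\end{proof}

\begin{proof}[Proof of Corollaries \ref{C1} and \ref{C2}]
The function $\rho\mapsto\rho^{\alpha/2}$ is convex for $\alpha>2$, which gives Corollary \ref{C1}. The function \eqref{cubic} satisfies (F) with $n=1$ and $\frac{10}3<p_1=4<6$. It is focusing when $(\beta_{jl})$ is positive semidefinite.
\end{proof}

For \eqref{power} we have $\la|u|_2^2=p(1-\ga_p)f_1$. So $D(u)=(N-\frac4{p-2})\la|u|_2^2$, which gives the growth rate stated in the introduction.

\begin{remark}\label{vortex}
Let $\theta$ be the polar angle in the $(x_1,x_2)$-plane. Theorem \ref{T1}\,(1) also holds if $u_j=e^{i\ell_j\theta}g_j$, where $\ell_j\in\mathbb Z$ and the $g_j$ are real and independent of $\theta$. Indeed, let $\mc H$ be the real space of $L^2$ functions of this form. By phase invariance, $\mc L$ acts on $\mc H$ and $i\mc H$ as $L_+$ and $L_-$ do above, with the potentials evaluated at $g$. Also $x\cdot\nabla u\in\mc H$. So the proofs of Lemmas \ref{scal}, \ref{crit1} and \ref{key} apply in $\mc H$, and the appendices do not use that $u$ is real.
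\end{remark}

\begin{remark}
Lemma \ref{crit1} also shows that the instability half of the Vakhitov--Kolokolov criterion \cite{VK} holds at any Morse index. Let $F$ be focusing, and let $(\la(\tau),u(\tau))$ be a $C^1$ curve of real solutions in $H^2$. Take $w=u'$ and $\eta=Bw$. Then $B^T\eta-L_-w=\la'u$ and $D=-\frac12\sum_j\la_j'\,(|u_j|_2^2)'$. So $u$ is unstable wherever this number is positive.
\end{remark}

\section{The non-Lipschitz case}

In this section $F$ is given by \eqref{two} with $2<p,q,r\le2^*$, and $u$ is a positive solution with $\la_1,\la_2>0$. Setting $A_1=u_1^{r_1-2}u_2^{r_2}$ and $A_2=u_1^{r_1}u_2^{r_2-2}$, we have
$$V_1=\mu_1u_1^{p-2}+\beta r_1A_1,\qquad V_2=\mu_2u_2^{q-2}+\beta r_2A_2 .$$
If $r_j<2$, then $A_j$ need not vanish at infinity. The following estimate is enough.

\begin{lemma}\label{pot}
For $j=1,2$, the function $V_j$ is bounded and $\limsup_{|x|\to\infty}V_j<\la_j$.
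\end{lemma}
\begin{proof}
We treat $j=1$. If $r_1\ge2$, then $V_1\to0$. So let $r_1<2$, and put
$$\kappa=\frac{r_2}{2-r_1}>1,\qquad y=\frac{u_2^\kappa}{u_1}.$$
Then $A_1=y^{2-r_1}$ and
$$\dv(u_1^2\nabla y)=u_1\Delta(u_2^\kappa)-u_2^\kappa\Delta u_1\ge\big(\kappa(\la_2-V_2)-\la_1+V_1\big)u_1^2y .$$
Choose $y_0>0$ such that $\la_1-\la_2<\beta r_1y_0^{2-r_1}<\la_1$. Since $A_1A_2=u_1^{2r_1-2}u_2^{2r_2-2}\to0$, we have $V_2\to0$ as $|x|\to\infty$ within the set $\{y>y_0\}$. Hence there are $c,R>0$ with
\begin{equation}\label{sub}
\dv(u_1^2\nabla y)\ge cu_1^2y\qquad\text{on }\{y>y_0\}\cap\{|x|>R\}.
\end{equation}

Let $M=\max\{y_0,\max_{|x|\le R}y\}$. Take a smooth, bounded, nondecreasing function $\chi$ which vanishes exactly on $(-\infty,M]$. Let $\zeta_\ell=\zeta(\cdot/\ell)$ be a standard cut-off function. Testing \eqref{sub} with $\chi(y)\zeta_\ell$ gives
$$c\int u_1^2y\,\chi(y)\zeta_\ell\le\frac C\ell\int|u_1^2\nabla y| .$$
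The field $u_1^2\nabla y=u_1\nabla(u_2^\kappa)-u_2^\kappa\nabla u_1$ is integrable. Letting $\ell\to\infty$, we get $y\le M$. So $V_1$ is bounded.

The Harnack inequality and interior estimates now give $|\nabla u_1|\le Cu_1$. Thus $\Delta y+C|\nabla y|\ge cy_0$ on the set in \eqref{sub}. Suppose $y(x_0)>y_0$ and $|x_0|>R+\ell$. The function $y-M|x-x_0|^2/\ell^2$ has an interior maximum in $B_\ell(x_0)$, at a point where $y>y_0$. There we obtain
$$cy_0\le\frac{2NM}{\ell^2}+\frac{2CM}\ell,$$
which is false for large $\ell$. Therefore $y\le y_0$ near infinity, and $\limsup V_1\le\beta r_1y_0^{2-r_1}<\la_1$.
\end{proof}

It follows by comparison that $u$ and $\nabla u$ decay exponentially. Moreover, $W$ is bounded and
\begin{equation}\label{split}
W=W^0-W^1,\qquad W^1=\diag\big(\beta r_j(2-r_j)^+A_j\big)\ge0,\qquad W^0\to0\text{ at infinity}.
\end{equation}

\begin{lemma}\label{check}
The assumptions of Lemma \ref{nonlin}\,(2) hold.
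\end{lemma}
\begin{proof}
The bound for $\mc L$ follows from Lemma \ref{pot} and \eqref{split}. Let $\alpha_0=\max\{p,q,r\}$. On a compact set $u_1,u_2$ are bounded away from zero, so there
$$|\nabla F(u+w)-\nabla F(u)-D^2F(u)w|\le C(|w|^2+|w|^{\alpha_0})\qquad\text{for all }w\in\C^2 .$$
This gives \eqref{cons}.

To prove \eqref{gard}, we use the equation for $u$ to write
\begin{gather*}
S(u+w)-S(u)=\frac12\sum_j\int\big(|\nabla w_j|^2+(\la_j-V_j)|w_j|^2\big)-\int E,\\
E=F(u+w)-F(u)-\frac12\sum_jV_j\big(|u_j+w_j|^2-u_j^2\big).
\end{gather*}
For $\alpha>1$ let
$$E_{j,\alpha}=|u_j+w_j|^\alpha-u_j^\alpha-\frac\alpha2u_j^{\alpha-2}\big(|u_j+w_j|^2-u_j^2\big).$$
If $\alpha\ge2$, then $|E_{j,\alpha}|\le C(|u|+|w|)^{\alpha-2}|w|^2$. If $\alpha<2$, the convexity of $z\mapsto|z|^\alpha$ and the concavity of $\rho\mapsto\rho^{\alpha/2}$ give
$$-\frac\alpha2u_j^{\alpha-2}|w_j|^2\le E_{j,\alpha}\le0.$$
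Now
$$E=\frac{\mu_1}pE_{1,p}+\frac{\mu_2}qE_{2,q}+\beta u_2^{r_2}E_{1,r_1}+\beta u_1^{r_1}E_{2,r_2}+\beta\prod_{j=1}^2\big(|u_j+w_j|^{r_j}-u_j^{r_j}\big),$$
and the product is at most $C(|u|+|w|)^{r-2}|w|^2$ in absolute value. Since $A_1,A_2$ are bounded, we obtain
$$-C|w|^2-H\le E\le H,\qquad H=C\sum_{\alpha\in\{p,q,r\}}\big(|u|^{\alpha-2}|w|^2+|w|^\alpha\big).$$
Here $|u|^{\alpha-2}\to0$ at infinity and $\int|w|^\alpha=o(\|w\|^2)$. So \eqref{gard} follows from Lemma \ref{pot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $u\in\mc P^-$, then Lemma \ref{scal} gives $\ip{L_+Y}Y<0$ and $\int Y_ju_j=0$. By \eqref{split} and Lemma \ref{crit2}, $u$ is linearly unstable. By Lemmas \ref{check} and \ref{nonlin}, it is orbitally unstable.

If $p,q,r>\bar p$, then every solution lies in $\mc P^-$ by \eqref{poh}. If $N=3,4$, then every positive $H^1$ solution has $\la_1,\la_2>0$ by \cite[Lemma 2.3]{LZ}. This proves the last assertion.
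\end{proof}

\appendix
\section{Proof of Lemma \ref{nonlin}}

Using the energy to control the infinite-dimensional part of a perturbation is a familiar idea; see \cite{GSS,LinZ}. We combine it with a rescaling at the time when the growth of the perturbation slows down.

The orbit $\mc O$ is a $C^1$ submanifold of $H^1$. Its tangent space $\mc T$ at $u$ is spanned by the functions $iu_je_j$ and $\partial_lu$, and $\mc A\mc T=0$. We have
\begin{equation}\label{tan}
\dist(u+w,\mc O)=\dist(w,\mc T)+o(\|w\|).
\end{equation}
In this appendix, distances and orthogonality refer to $H^1$.

\medskip\noindent\emph{Step 1: the linear flow.}
The operator $\mc A$ is a bounded perturbation of $i\Delta$, so it generates a group on $L^2$. It is a relatively compact perturbation of $-i\mc L_0$, where $\mc L_0=-\Delta+\la$ in case (1), and $\mc L_0=\mc L+C\mathbf 1_\Omega$ in case (2). After complexification, the spectrum of $-i\mc L_0$ is purely imaginary. In case (1) the operator is skew-adjoint. In case (2) this follows from the coercivity of $\mc L_0$ and the Lax--Milgram lemma.

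By the analytic Fredholm theorem, the spectrum of $\mc A$ in $\{\operatorname{Re}z>0\}$ is discrete. Let $\mc A\xi=s\xi$ with $s>0$ and $\|\xi\|=1$. We fix $\sigma\in(0,s)$ such that the line $\operatorname{Re}z=\sigma$ lies in the resolvent set. Then
\begin{equation}\label{liou}
|e^{t\mc A}y|_2\le Ce^{\sigma t}\ \text{ for all }t\in\R\qquad\Longrightarrow\qquad y=0 .
\end{equation}
To see this, let $g(t)=e^{t(\mc A-\sigma)}y$, and take a scalar function $\phi$ with $\hat\phi\in C_c^\infty(\R)$. Define an operator-valued Schwartz function $K$ by $\hat K(\tau)=\hat\phi(\tau)(i\tau+\sigma-\mc A)^{-1}$. Since $K(t)$ commutes with the group, $K*g$ is again an orbit of $e^{t(\mc A-\sigma)}$. Hence
$$\phi*g=(\partial_t+\sigma-\mc A)(K*g)=0.$$
As $\phi$ is arbitrary, $g=0$.

\medskip\noindent\emph{Step 2: an energy estimate.}
We claim that there are a continuous seminorm $\nu$ on $H^1$ and a function $0\le\vartheta(w)\le C\|w\|$ with three properties. First, for small $\|w\|$,
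\begin{equation}\label{A1}
c\|w\|^2\le S(u+w)-S(u)+C\nu(w)^2 .
\end{equation}
Second, along a solution $\Psi=u+w$, and while $\|w\|$ is small,
\begin{equation}\label{A2}
\Big|\frac d{dt}\nu(w)^2\Big|\le C\|w\|\,\vartheta(w).
\end{equation}
Third, $\vartheta(\delta_nw_n)=o(\delta_n)$ whenever $\delta_n\to0^+$ and $w_n\rightharpoonup0$ in $H^1$.

In case (1), take $\nu(w)=|w|_2$ and $\vartheta(w)=\|\nabla F(u+w)-\nabla F(u)\|_{H^{-1}}$. The claims hold because $S$ is of class $C^2$, the operator $D^2F(u):H^1\to H^{-1}$ is compact, and
$$\frac d{dt}|w|_2^2=2\ip{i(\nabla F(u+w)-\nabla F(u))}w .$$
In case (2), take $\nu(w)^2=\vartheta(w)^2=\sum_l\ip w{\varphi_l}^2$. By Rellich's theorem, finitely many $\varphi_l\in C_c^\infty$ can be chosen so that \eqref{gard} implies \eqref{A1}. Then \eqref{cons} gives \eqref{A2}.

\medskip\noindent\emph{Step 3: rescaled limits.}
Let $\Psi_n$ be weakly continuous, mass-preserving solutions of $\partial_t\Psi=-iS'(\Psi)$ on intervals which contain $0$ and exhaust $J=[0,\infty)$ or $J=\R$. Suppose that $\rho_n\to0^+$ and
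$$\sup_t\dist(\Psi_n(t),\mc O)\to0,\qquad\|\Psi_n(0)-u\|\le\rho_n,\qquad\sup_tS(\Psi_n(t))\le S(u)+C\rho_n^2 .$$
We claim that $w_n=(\Psi_n-u)/\rho_n$ is bounded in $H^1$ on compact subsets of $J$. Moreover, along a subsequence, $w_n(t)\rightharpoonup e^{t\mc A}w_0$ for every $t\in J$, with some $w_0\in H^1$.

The $L^2$ and $H^1$ topologies agree on $\mc O$. So for large $n$, \eqref{A1} and \eqref{A2} apply as long as $|\Psi_n(t)-u|_2$ stays below a fixed small number. During that time, Gronwall's lemma gives $\|w_n(t)\|\le Ce^{C|t|}$. Since $\Psi_n$ is continuous in $L^2$, this bound extends to any compact interval when $n$ is large. By \eqref{cons}, which holds in both cases,
$$\frac d{dt}\ip{w_n}\varphi=\ip{\mc Aw_n}\varphi+o(1)$$
locally uniformly in $t$, for each $\varphi\in C_c^\infty$. The claim follows from the Arzel\`a--Ascoli theorem and uniqueness for the linear equation.

\medskip\noindent\emph{Step 4: the contradiction.}
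Suppose that $u$ is not orbitally unstable. Then there are $\delta_n\to0^+$ and global admissible solutions, written in the variables $\Psi$, such that
$$\Psi_n(0)=u+\delta_n\xi,\qquad d_n(t):=\dist(\Psi_n(t),\mc O)\le\frac1n\quad\text{for all }t\ge0.$$
They satisfy $S(\Psi_n(t))\le S(u)+C\delta_n^2$. By Step 3 and \eqref{tan}, the quotient $d_n/\delta_n$ is bounded on compact intervals, and
$$\liminf_{n\to\infty}\frac{d_n(t)}{\delta_n}\ge e^{st}\dist(\xi,\mc T).$$
We have $\xi\notin\mc T$ and $s>\sigma$. Hence $M_n=\sup_{t\ge0}e^{-\sigma t}d_n(t)$ satisfies $M_n/\delta_n\to\infty$. Choose $t_n$ with $e^{-\sigma t_n}d_n(t_n)\ge M_n/2$, and let $\rho_n=d_n(t_n)$. Then
\begin{equation}\label{slow}
t_n\to\infty,\qquad\frac{\delta_n}{\rho_n}\to0,\qquad d_n(t_n+t)\le2e^{\sigma t}\rho_n\quad\text{for }t\ge-t_n .
\end{equation}
After a translation and a change of phases, we may assume that $u$ is a point of $\mc O$ nearest to $\Psi_n(t_n)$. Let $w_n(t)=(\Psi_n(t_n+t)-u)/\rho_n$. Then $\|w_n(0)\|=1$ and $w_n(0)\perp\mc T$.

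By Step 3 with $J=\R$, we have $w_n(t)\rightharpoonup w(t)=e^{t\mc A}w_0$, where $w_0\perp\mc T$. By \eqref{tan} and \eqref{slow},
$$\dist(w(t),\mc T)\le2e^{\sigma t}\qquad\text{for all }t\in\R .$$
For each $h\in\R$, the operator $e^{h\mc A}-1$ vanishes on $\mc T$. So \eqref{liou} applies to $y=(e^{h\mc A}-1)w_0$, and $w$ is constant. Letting $t\to-\infty$ gives $w_0\in\mc T$, and therefore $w_0=0$.

Thus $w_n(t)\rightharpoonup0$ for every $t$. Fix $T>0$. By \eqref{A2}, the third property in Step 2 and dominated convergence,
$$\nu(w_n(0))^2-\nu(w_n(-T))^2\to0 .$$
Since $\mc T$ is finite dimensional, we also have
$$\limsup_{n\to\infty}\|w_n(-T)\|=\limsup_{n\to\infty}\dist(w_n(-T),\mc T)\le2e^{-\sigma T}.$$
As $T$ is arbitrary, $\nu(w_n(0))\to0$. Now \eqref{A1} gives
$$c\le C\frac{\delta_n^2}{\rho_n^2}+C\nu(w_n(0))^2\to0,$$
a contradiction.\qed

\section{A decay result}

Exponential decay is not available when some $\la_j\le0$. We use instead a Morawetz identity, in which the multipliers do not appear.

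\begin{lemma}\label{decay}
Assume {\rm(F)} with all $p_k\ge\bar p$. Then every complex $H^1$ solution of \eqref{ell}, with any $\la_j\in\R$, satisfies $|x|\nabla u\in L^2$.
\end{lemma}
\begin{proof}
Let $\langle x\rangle=(1+|x|^2)^{1/2}$. For $\ell,R\ge1$ put
$$\omega=\frac{\langle x\rangle^\ell}{\langle x/R\rangle^\ell},\qquad X=\omega^2x .$$
The weight $\omega$ is bounded and radially nondecreasing, so $DX\ge\omega^2\,\mathrm{Id}$. Also $|D^j(\omega^2)|\le C\omega^2\langle x\rangle^{-j}$, with $C$ independent of $R$. We test \eqref{ell} with $X\cdot\nabla u+\frac12(\dv X)u$. Since $DX$ is bounded, the usual cut-off argument applies, and it gives
$$\sum_j\int DX(\nabla u_j,\nabla\bar u_j)=\frac14\int\Delta(\dv X)|u|^2+\frac12\int(\dv X)\big(u\cdot\nabla F(u)-2F(u)\big).$$
As $u$ is bounded, it follows that for any $2<\alpha\le\min_kp_k$,
\begin{equation}\label{mor}
\int\omega^2|\nabla u|^2\le C\int\omega^2\big(\langle x\rangle^{-2}+|u|^{\alpha-2}\big)|u|^2 .
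\end{equation}

Take $\ell=1$ and $\alpha=\bar p$. Then $\omega\le\langle x\rangle$ and $|\nabla\omega|\le C$. Let $g=\chi|u|$, where $0\le\chi\le1$ is smooth, vanishes on $B_\rho$ and equals $1$ outside $B_{\rho+1}$. The Sobolev inequality $|h|_2\le C|\nabla h|_{2N/(N+2)}$ and the H\"older inequality give
$$|\omega g^{1+2/N}|_2\le C|g|_2^{2/N}\big(|\omega\nabla g|_2+|g|_2\big).$$
Hence \eqref{mor} yields
$$\int\omega^2|\nabla u|^2\le C_\rho+C\Big(\int_{|x|>\rho}|u|^2\Big)^{2/N}\int\omega^2|\nabla u|^2 .$$
We fix $\rho$ large, absorb the last term, and let $R\to\infty$.
\end{proof}

The same identity determines the sign of the multiplier for scalar equations, without any positivity or symmetry.

\begin{corollary}
Let $c_k\in\R$ and $2<p_k\le2^*$. If $-\Delta u+\la u=\sum_kc_k|u|^{p_k-2}u$ has a nonzero complex $H^1$ solution, then $\la\ge0$. In particular, for $\mu<0$ and $2<p<2^*$, equation \eqref{soave} has no normalized solution.
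\end{corollary}
\begin{proof}
Suppose $\la<0$. The proof of \eqref{mor} used neither the signs of the $F_k$ nor $p_k\ge\bar p$. Testing the equation with $\omega^2u$ and using \eqref{mor}, we get
$$|\la|\int\omega^2|u|^2\le C\int\omega^2\big(\langle x\rangle^{-2}+|u|^{\alpha-2}\big)|u|^2 .$$
The bracket vanishes at infinity, so the left side is bounded independently of $R$. Thus $\langle x\rangle^\ell u\in L^2$ for every $\ell$. By local elliptic estimates, $\sum_kc_k|u|^{p_k-2}=o(|x|^{-1})$. By Kato's theorem \cite{Ka}, a Schr\"odinger operator with such a bounded potential has no positive eigenvalue. Hence $u=0$.

Finally, solutions of \eqref{soave} satisfy $\la|u|_2^2=\mu(1-\ga_p)\int|u|^p$, which is negative if $\mu<0$.
\end{proof}

\end{document}
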